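\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{asum}[theo]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp decay for the spin-boson model]{Sharp spectral measure and time decay estimates for the spin-boson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shiba relation for the massless spin-boson model, in frequency and in real time. Whenever the static susceptibility $\chi$ is finite, the ground state autocorrelation of the spin behaves for large times like $\chi^2$ times that of the free field. For an Ohmic bath this is the $t^{-2}$ law, with its exact constant and with no smallness assumption on the coupling. We also show that, at every coupling strength, the spectrum above the ground state energy is purely absolutely continuous.
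\end{abstract}

\maketitle

\section{Introduction}

This paper determines the long time behaviour of the zero temperature correlations of a two-level system coupled to a massless Bose field. We begin with the free field. Let $\cF=\cF(L^2(\R_+))$ be the bosonic Fock space over $\R_+=(0,\infty)$, let $H_f=\dG(k)$ be the field energy, and set $\phi(f)=a(f)+a^*(f)$. For a real coupling function $v$, the vacuum autocorrelation of $\phi(v)$ is
\[
C_0(t)=\int_0^\infty e^{-itk}J(k)\,dk,\qquad J=v^2 .
\]
The usual choice \cite{Leg,We} is
\begin{equation}\label{standard}
J(k)=\alpha k^se^{-k/\omega_c},\qquad\text{for which}\qquad C_0(t)=\frac{\alpha\,\Gamma(1+s)}{(\omega_c^{-1}+it)^{1+s}} .
\end{equation}
The bath is called Ohmic if $s=1$, sub-Ohmic if $0<s<1$ and super-Ohmic if $s>1$. The spin-boson Hamiltonian is
\[
H=\Delta(1-\sigma_x)+H_f+\sigma\phi(v)\qquad\text{on }\cH=\C^2\otimes\cF,
\]
where $\Delta>0$, and $\sigma_x$ and $\sigma=\sigma_z$ are Pauli matrices. We write $E=\inf\operatorname{spec}H$ and $K=H-E$. When $H$ has a normalized ground state $\psi$, the autocorrelation of the spin and the static susceptibility are
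\begin{equation}\label{defC}
C(t)=(\sigma\psi,e^{-itK}\sigma\psi),\qquad \chi=2(\sigma\psi,K^{-1}\sigma\psi).
\end{equation}
The \emph{Shiba relation} predicts that $\sigma\psi$ has a spectral density $\rho$ for $K$, and that
\begin{equation}\label{shiba}
\rho(\omega)\sim\chi^2J(\omega)\quad(\omega\to0),\qquad C(t)\sim\chi^2C_0(t)\quad(t\to\infty),
\end{equation}
however strong the coupling, as long as $\chi$ is finite. It originates in Shiba's work on magnetic impurities \cite{Sh}. Sassetti and Weiss \cite{SW} derived it for the spin-boson model from a formal series; see also \cite{We}. We shall prove (\ref{shiba}).

In imaginary time the model is an Ising ferromagnet on the line, and much is known \cite{SD,Sp}. The susceptibility increases with the coupling and is finite when the coupling is small \cite{HHS3}. In the Ohmic case it becomes infinite at large coupling, where the spin localizes \cite{Sp,BHKP}. Ground states for infrared singular couplings were constructed by Hasler and Herbst \cite{HH} at weak coupling, and by Hasler, Hinrichs and Siebert \cite{HHS1} under a bound on the susceptibility. The imaginary time form of (\ref{shiba}) is due to Newman and Spohn \cite{NS}; see also \cite{Ao}. Such a result controls a primitive of the spectral measure near zero, which does not imply any decay of $C(t)$.

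The picture in real time is less complete. A non-perturbative study of radiative decay was proposed by H\"ubner and Spohn \cite{HS}. A first question is whether $H$ can have singular spectrum above $E$, and in particular excited bound states. At weak coupling, this has been studied for related models in \cite{BFS,BFSS,DJ,FGS}, among others. At arbitrary coupling, Georgescu, G\'erard and M\o ller \cite{GGM} exclude singular continuous spectrum. They do not exclude eigenvalues, and their infrared assumptions rule out $s\le1$. As for the dynamics, De Roeck and Kupiainen \cite{DK} prove relaxation to the ground state, and Bony and Faupin \cite{BF} prove polynomial upper bounds for local decay in non-relativistic QED, both at weak coupling. To our knowledge, (\ref{shiba}) has not been proved for any $\alpha>0$ in (\ref{standard}).

At low energy we follow the strategy that Bouclet and Burq \cite{BB} devised for asymptotically Euclidean Laplacians. One proves a Mourre estimate for $K/\lambda$, uniformly as $\lambda\to0$, with a generator of dilations cut off at the scale $\lambda$. Bounds on the heat semigroup then serve twice: they make the errors in the commutator small, and they give the exact power of $\lambda$ when the abstract weights are removed. In \cite{BB} these bounds come from the Nash inequality. Here they come from correlation inequalities. The form of the conjugate operator in Fock space, and its use together with the gap of an infrared cutoff Hamiltonian, are taken from \cite{FGS,BF}. Away from the threshold we need a different argument, which replaces the Fermi golden rule by a study of the emission amplitudes of all orders.

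Throughout the paper the coupling function is as follows.

\begin{asum}\label{A1}
The function $v$ is smooth and positive on $\R_+$, and there is $s>0$ such that, for all $j,m\ge0$,
\[
|(k\partial_k)^jv(k)|\le C_{jm}\,k^{s/2}\scal{k}^{-m}.
\]
\end{asum}

This covers (\ref{standard}) for all $\alpha,s,\omega_c>0$. Bosons in $\R^3$ with energy $|p|$ and form factor $g$ reduce to this setting, with $J(k)=k^2\int_{\mathbb S^2}|g(k\theta)|^2d\theta$. Indeed, only the modes $f(|p|)g(p)$ interact with the spin.

It is useful to define $\chi$ without assuming that $\psi$ exists. Let $\Omega$ be the tensor product of $2^{-1/2}(1,1)$ with the vacuum, and set
\[
G(\tau)=\lim_{T\to\infty}\frac{(\Omega,e^{-TH}\sigma e^{-\tau H}\sigma e^{-(T-\tau)H}\Omega)}{(\Omega,e^{-2TH}\Omega)},\qquad\chi=2\int_0^\infty G(\tau)\,d\tau .
\]
The limit exists and is nonnegative. If $\chi<\infty$, then $H$ has a simple ground state $\psi$, and $\chi$ is given by (\ref{defC}). These facts are recalled in Section \ref{secIR}.

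Our first two results concern the spectral measure and the resolvent.

\begin{theo}\label{thmeasure}
Suppose that Assumption \ref{A1} holds and that $\chi<\infty$. Then the spectral measure of $K$ in the vector $\sigma\psi$ has a density $\rho\in C^\infty(\R_+)$. For every $j\ge0$,
\begin{align}
\frac{d^j}{d\omega^j}\big(\rho(\omega)-\chi^2J(\omega)\big)&=o(\omega^{s-j}),&&\omega\to0,\label{low}\\
\rho^{(j)}(\omega)&=O(\omega^{-1-j}),&&\omega\to\infty.\label{high}
\end{align}
\end{theo}

Let $b=k\partial_k+\frac12$, and let $A=\dG(ib)$ be the generator of dilations. The next theorem does not require $\chi$ to be finite.

\begin{theo}\label{thres}
Suppose that Assumption \ref{A1} holds. Then the spectrum of $H$ in $(E,\infty)$ is purely absolutely continuous. In particular, $H$ has no excited eigenvalue. For every compact interval $I\subset(E,\infty)$ and every integer $m\ge1$,
\[
\sup_{\operatorname{Re}z\in I,\ \operatorname{Im}z\ne0}\big\|\scal A^{-m}(H-z)^{-m}\scal A^{-m}\big\|<\infty .
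\]
\end{theo}

For the evolution we obtain the following asymptotics, with no energy cutoff.

\begin{theo}\label{thtime}
Suppose that Assumption \ref{A1} holds and that $\chi<\infty$. Then
\[
C(t)=\chi^2C_0(t)+o(|t|^{-1-s}),\qquad|t|\to\infty .
\]
If $J(k)\sim\alpha k^s$ as $k\to0$, with $\alpha>0$, then $C(t)\sim\alpha\chi^2\,\Gamma(1+s)(it)^{-1-s}$. In the Ohmic case this reads $C(t)\sim-\alpha\chi^2t^{-2}$.
\end{theo}

We shall use some standard facts about Fock space (see \cite{DG}). Inner products are antilinear in the first variable, and $N=\dG(1)$. One has
\begin{equation}\label{Ntau}
\|a(f)u\|\le\|k^{-1/2}f\|\,\|H_f^{1/2}u\|,\qquad\|a^*(f)u\|^2=\|a(f)u\|^2+\|f\|^2\|u\|^2 .
\end{equation}
The operator $H$ is self-adjoint, bounded below, and commutes with the parity $\sigma_x(-1)^N$. Moreover $D(H^j)=D(H_f^j)$ for all $j$. We denote by $\cD$ the Fr\'echet space $\bigcap_jD(H^j)$. For $k\in\R_+^m$, let $|k|=k_1+\dots+k_m$ and $a(k)=a(k_1)\cdots a(k_m)$, and let $\hat k_i$ be $k$ with $k_i$ removed. For $u\in\cD$ we have
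\begin{equation}\label{kernel}
\int k_1\cdots k_m\,\|H_f^ja(k)u\|^2dk\le\|H_f^{j+m/2}u\|^2
\end{equation}
and the pull-through formula
\begin{equation}\label{pull}
(H+|k|)a(k)u=a(k)Hu-\sum_{i=1}^mv(k_i)\,\sigma a(\hat k_i)u .
\end{equation}
Finally, $\Pi_l$ is the orthogonal projection of $L^2(\R_+)$ onto the step functions of the partition of $[2^{-l},2^l]$ into intervals of length $2^{-l}$. These projections have finite rank and increase to $1$.

The paper is organized as follows. Section \ref{secComm} gives low energy Mourre estimates under a condition on the infrared cutoff Hamiltonians. Section \ref{secIR} derives this condition from the finiteness of $\chi$. In Section \ref{secMeas} we prove (\ref{low}). In Section \ref{secTime} we deduce Theorem \ref{thtime} from Theorem \ref{thmeasure}. Section \ref{secHigh} treats the energies away from the threshold; it proves Theorem \ref{thres} and completes the proof of Theorem \ref{thmeasure}.

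\section{Commutator estimates}\label{secComm}

In this section we estimate the resolvent of $K/\lambda$ uniformly as $\lambda\to0$. We first state the abstract result that we use. Given a self-adjoint operator $B$, we write $\delta T=[T,iB]$ for the derivative of $e^{-i\theta B}Te^{i\theta B}$ at $\theta=0$.

\begin{theo}[Jensen, Mourre and Perry]\label{JMP}
Let $P\ge0$ and $B$ be self-adjoint, and let $T=(P+1)^{-1}$. Assume that $\theta\mapsto e^{-i\theta B}Te^{i\theta B}$ is smooth in norm, with $\|\delta^jT\|\le M_j$ for all $j$. Assume also that
\[
\one_I(P)\,\delta P\,\one_I(P)\ge c\,\one_I(P)
\]
for a bounded open interval $I$ and some $c>0$. Then the spectrum of $P$ in $I$ is purely absolutely continuous. For $I'\Subset I$ and $m\ge1$,
\[
\|\scal B^{-m}(P-z)^{-m}\scal B^{-m}\|\le C_m,\qquad\operatorname{Re}z\in I',\ \operatorname{Im}z\ne0 .
\]
If $u\in\bigcap_mD(B^m)$, then the spectral density of $u$ is smooth on $I$, and its $j$-th derivative is bounded on $I'$ by $C_j'\|\scal B^{j+1}u\|^2$. The sequences $(C_m)$ and $(C'_j)$ depend only on $I$, $I'$, $c$ and $(M_j)$.
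\end{theo}

This is \cite[Theorem 2.2]{JMP}, applied to the bounded operator $-T$. One returns to $P$ through the identity $(P-z)^{-1}=\zeta T(\zeta-T)^{-1}$, with $\zeta=(1+z)^{-1}$, and then uses Stone's formula. The constants are uniform because a direct sum of pairs $(P,B)$ with the same data satisfies the same assumptions.

For $0<\lambda\le1$, we separate the soft bosons from the others:
\[
\cH=\cH_\lambda\otimes\cF^<,\qquad\cH_\lambda=\C^2\otimes\cF(L^2(\lambda,\infty)),\qquad\cF^<=\cF(L^2(0,\lambda)).
\]
Let $H_\lambda$ be the spin-boson Hamiltonian on $\cH_\lambda$ with coupling function $v\one_{k>\lambda}$. Set $E_\lambda=\inf\operatorname{spec}H_\lambda$ and $K_\lambda=H_\lambda-E_\lambda$. We identify $\cH_\lambda$ with the subspace of $\cH$ with no soft boson, so that $H_\lambda$ is a compression of $H$. The union of the form domains of the $H_\lambda$ is a form core for $H$. Hence $E_\lambda$ decreases to $E$ as $\lambda\to0$.

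The following condition plays the role of the uncertainty condition of \cite{BB}.

\begin{asum}\label{A2}
There is $c_0>0$ such that, for all small $\lambda>0$:
\begin{enumerate}
\item[(i)] $K_\lambda+h\sigma+c_0h^2\ge0$ for every $h\in\R$;
\item[(ii)] the spectrum of $K_\lambda$ in $[0,\lambda/2]$ consists of the simple eigenvalue $0$.
\end{enumerate}
\end{asum}

We denote by $\psi_\lambda$ a normalized ground state of $K_\lambda$. Letting $h\to0$ in (i) shows that $(\psi_\lambda,\sigma\psi_\lambda)=0$. With $H_f^<$ the field energy on $\cF^<$, we set
\[
P=\frac K\lambda,\qquad P_0=\frac{K_\lambda+H_f^<}{\lambda},\qquad W=\frac{\sigma\phi(v\one_{k<\lambda})}{\lambda},\qquad\varepsilon=\lambda^{s/2}.
\]
Thus $P=P_0+W+(E_\lambda-E)/\lambda$.

Fix a smooth function $0\le\vartheta\le1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. The conjugate operator is
\[
A_\lambda=\dG(ib_\lambda),\qquad b_\lambda=\xi\partial_k+\tfrac12\xi',\qquad\xi(k)=k\,\vartheta(k/\lambda).
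\]
It is self-adjoint because the vector field $\xi\partial_k$ is complete on $\R_+$, and it acts only on $\cF^<$. Until Section \ref{secHigh}, $\delta$ refers to $B=A_\lambda$.

Let $\cG$ be the form domain of $H$ with the norm $\|(P_0+1)^{1/2}u\|$, and let $\cG^*\supset\cH$ be its dual. For an operator $T$ between two of the spaces $\cG,\cH,\cG^*$, we write $T=\cO(r)$ if $e^{-i\theta A_\lambda}Te^{i\theta A_\lambda}$ is norm smooth in $\theta$ and $\|\delta^jT\|\le C_jr$ for all $j\ge0$, with $C_j$ independent of small $\lambda$.

For $f\in C_0^\infty(\R)$ with a compactly supported almost analytic extension $\tilde f$, we use the Helffer--Sj\"ostrand formula and its first variation:
\begin{align*}
f(P)&=\frac1\pi\int_\C\bar\partial\tilde f(z)\,(P-z)^{-1}d^2z,\\
f^\sharp&:=-\frac1\pi\int_\C\bar\partial\tilde f(z)\,(P_0-z)^{-1}W(P_0-z)^{-1}d^2z .
\end{align*}
The upper bounds on commutators are contained in the next proposition.

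\begin{prop}\label{upper}
Under Assumption \ref{A2}, $(E_\lambda-E)/\lambda=O(\varepsilon^2)$. As operators from $\cG$ to $\cG^*$,
\begin{equation}\label{up1}
P_0=\cO(1),\qquad W=\cO(\varepsilon),\qquad\sigma=\cO(\lambda^{1/2}).
\end{equation}
As operators from $\cG^*$ to $\cG$, $(P+1)^{-1}$ and $f(P_0)$ are $\cO(1)$, and
\begin{equation}\label{up2}
f^\sharp=\cO(\varepsilon),\qquad f(P)=f(P_0)+f^\sharp+\cO(\varepsilon^2).
\end{equation}
\end{prop}

The lower bound is a strict Mourre estimate.

\begin{prop}\label{lower}
Let $I\Subset(0,\frac12)$ be an interval. Under Assumption \ref{A2}, for all small $\lambda$,
\[
\one_I(P)\,[P,iA_\lambda]\,\one_I(P)\ge\tfrac12(\inf I)\,\one_I(P).
\]
\end{prop}

Together they give the following.

\begin{theo}\label{uniform}
Under Assumption \ref{A2}, the conclusions of Theorem \ref{JMP} hold for $P=K/\lambda$ and $B=A_\lambda$ on every open interval $I\Subset(0,\frac12)$, with constants independent of small $\lambda$.
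\end{theo}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $g$ be supported in $(0,\lambda]$, with $|g|\le Ck^{s/2}$. By (\ref{Ntau}) on $\cF^<$,
\begin{equation}\label{phi2}
\phi(g)^2\le4\|k^{-1/2}g\|^2H_f^<+2\|g\|^2\le C\varepsilon^2(H_f^<+\lambda).
\end{equation}
The self-adjoint operator $\phi(g)$ acts on $\cF^<$, while $K_\lambda$ and $\sigma$ act on $\cH_\lambda$. By the spectral theorem, we may therefore substitute $h=\mp\phi(g)/\varepsilon$ in Assumption \ref{A2}(i). This gives
\begin{equation}\label{small}
\pm\sigma\phi(g)\le\varepsilon K_\lambda+c_0\varepsilon^{-1}\phi(g)^2\le C\varepsilon\lambda(P_0+1).
\end{equation}
The choice $h=\phi(v\one_{k<\lambda})$ gives $H-E_\lambda\ge H_f^<-C\varepsilon^2(H_f^<+\lambda)$. Hence $0\le E_\lambda-E\le C\varepsilon^2\lambda$ for small $\lambda$. The choice $h=\mp\lambda^{1/2}$ gives $\pm\sigma\le C\lambda^{1/2}(P_0+1)$.

Conjugation by $e^{-i\theta A_\lambda}$ fixes $\sigma$ and $K_\lambda$. It transports $k$ and $v\one_{k<\lambda}$ along the flow of $\xi\partial_k$, which is the identity near $k=\lambda$. The conjugated forms are therefore smooth in $\theta$, and for $j\ge1$,
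\[
\delta^jP_0=\lambda^{-1}\dG\big((\xi\partial_k)^jk\big),\qquad\delta^jW=\lambda^{-1}\sigma\phi(b_\lambda^jv).
\]
The functions $(\xi\partial_k)^jk$ and $b_\lambda^jv$ vanish for $k\ge\lambda$ and are bounded by $C_jk$ and $C_jk^{s/2}$ respectively. With (\ref{small}), this proves (\ref{up1}).

It follows that the forms $P+1$ and $P_0+1$ are uniformly equivalent for small $\lambda$. So, for bounded $z$, the resolvents of $P$ and $P_0$ map $\cG^*$ to $\cG$ with norm at most $C/\operatorname{dist}(z,[0,\infty))$. We now iterate the identity
\[
\delta(P-z)^{-1}=-(P-z)^{-1}\,\delta P\,(P-z)^{-1}
\]
and its analogue for $P_0$. Both resolvents are then $\cO(1)$, with constants polynomial in $1/\operatorname{dist}(z,[0,\infty))$. Inserting the second order resolvent identity in the Helffer--Sj\"ostrand formula gives (\ref{up2}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Take a real $f\in C_0^\infty(0,\frac12)$ equal to $1$ on $I$. On the range of $f(P_0)$, we have $K_\lambda=0$ by Assumption \ref{A2}(ii), and every soft boson has energy less than $\lambda/2$. Hence $\delta P_0=\lambda^{-1}\dG(\xi)$ coincides with $P_0$ on this range. By Proposition \ref{upper},
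\[
f(P)(\delta P-P)f(P)=f(P_0)(\delta P_0-P_0)f(P_0)+O(\varepsilon)=O(\varepsilon)
\]
in operator norm. It remains to multiply on both sides by $\one_I(P)$.
\end{proof}

\section{The infrared region}\label{secIR}

We now check the condition used in the previous section.

\begin{prop}\label{gap}
If $\chi<\infty$, then Assumption \ref{A2} holds with $c_0=\chi/2$, and $H$ has a ground state.
\end{prop}

The proof uses three known facts. In the first two we allow $\lambda=0$, with $H_0=H$ and $K_0=K$.

\emph{Positivity} \cite{Sp,HHS2}. In the Schr\"odinger representation of the field, with $\sigma$ diagonal, $e^{-t(H_\lambda+h\sigma)}$ is positivity improving and $\Omega$ is a positive constant function. Hence
\begin{equation}\label{bloch}
\inf\operatorname{spec}(H_\lambda+h\sigma)=-\lim_{T\to\infty}\frac1{2T}\log(\Omega,e^{-2T(H_\lambda+h\sigma)}\Omega).
\end{equation}
A ground state, if there is one, is simple and is not orthogonal to $\Omega$.

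\emph{The Feynman--Kac formula} \cite{SD,HHS2}. Let $(X_t)_{t\in\R}$ be the stationary Markov process on $\{\pm1\}$ which changes sign at rate $\Delta$. Set $M=\int_{-T}^TX_t\,dt$ and
\[
S=\frac12\int_{-T}^T\int_{-T}^T\Big(\int_\lambda^\infty J(k)e^{-k|t-t'|}dk\Big)X_tX_{t'}\,dt\,dt' .
\]
Then $(\Omega,e^{-2T(H_\lambda+h\sigma)}\Omega)=\mathbb E[e^{S-hM}]$. Inserting $\sigma$ at time $t$ on the left amounts to inserting $X_t$ on the right.

\emph{The massive case} \cite{AH,DG}. For $\lambda>0$, the spectrum of $K_\lambda$ in $[0,\lambda)$ is discrete.

Let $\scal{\,\cdot\,}_{\lambda,T}=\mathbb E[\,\cdot\,e^S]/\mathbb E[e^S]$. If the time integrals are replaced by Riemann sums, this becomes a finite Ising model with ferromagnetic pair interactions. The inequalities of Griffiths \cite{Gr} and of Griffiths, Hurst and Sherman \cite{GHS} pass to the limit by dominated convergence.

By Griffiths' inequalities, $\scal{X_tX_{t'}}_{\lambda,T}$ is nonnegative, and it increases when the time interval grows or $\lambda$ decreases. It therefore has a limit $G_\lambda(|t-t'|)$ as $T\to\infty$, and
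\begin{equation}\label{grif}
0\le\scal{X_tX_{t'}}_{\lambda,T}\le G_\lambda(|t-t'|)\le G(|t-t'|).
\end{equation}
If $K_\lambda$ has a ground state $\psi_\lambda$, then $e^{-TK_\lambda}\Omega$ converges to a nonzero multiple of it, so
\begin{equation}\label{Glambda}
G_\lambda(\tau)=(\sigma\psi_\lambda,e^{-\tau K_\lambda}\sigma\psi_\lambda).
\end{equation}
For $\lambda=0$ this shows that the two definitions of $\chi$ agree.

\begin{lemm}\label{heat}
Let $\chi<\infty$ and $\lambda\ge0$. Then $K_\lambda+h\sigma+\chi h^2/2\ge0$ for all $h\in\R$. Consequently, for $0<r\le r'$,
\begin{equation}\label{sandwich}
\big\|(K_\lambda+r')^{-1/2}\sigma(K_\lambda+r)^{-1/2}\big\|\le\Big(\frac{\chi}{2r}\Big)^{1/2}.
\end{equation}
\end{lemm}

\begin{proof}
The function $h\mapsto\log\scal{e^{hM}}_{\lambda,T}$ is even. By the Griffiths--Hurst--Sherman inequality, its third derivative is nonpositive for $h\ge0$. Together with (\ref{grif}), this gives
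\[
\log\scal{e^{hM}}_{\lambda,T}\le\tfrac12h^2\scal{M^2}_{\lambda,T}\le T\chi h^2 .
\]
The first claim now follows from (\ref{bloch}). Taking $h=\pm(2r/\chi)^{1/2}$ gives (\ref{sandwich}) for $r'=r$, and hence for $r'\ge r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Lemma \ref{heat} gives (i). For the rest we apply the compactness method of \cite{HHS1} to all low-lying eigenvectors.

Let $\lambda_n\to0$, and let $u_n$ be a normalized eigenvector of $K_{\lambda_n}$ with eigenvalue $e_n\le\lambda_n/2$. The pull-through formula gives
\[
a(k)u_n=-\one_{k>\lambda_n}v(k)(K_{\lambda_n}+k-e_n)^{-1}\sigma u_n .
\]
We use (\ref{sandwich}) with $r=r'=k-e_n\ge k/2$, and note that $\|(K_{\lambda_n}+r)^{1/2}u_n\|=k^{1/2}$. We obtain
\begin{equation}\label{onebos}
\|a(k)u_n\|\le(2\chi)^{1/2}\,v(k)k^{-1/2}.
\end{equation}
The right-hand side is in $L^2(\R_+)$, so $(u_n,Nu_n)$ is bounded. Differentiating the resolvent in $k$ shows that, on each compact subset of $\R_+$ and for large $n$, the functions $k\mapsto a(k)u_n$ are uniformly Lipschitz. With (\ref{onebos}), this gives
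\[
\lim_{l\to\infty}\limsup_{n\to\infty}\,(u_n,\dG(1-\Pi_l)u_n)=\lim_{l\to\infty}\limsup_{n\to\infty}\|(1-\Pi_l)a(\cdot)u_n\|^2=0 .
\]
The projection $\Gamma(\Pi_l)\one_{N\le p}$ has finite rank, and its complement is bounded by $\dG(1-\Pi_l)+N/p$. Thus $(u_n)$ is relatively compact in $\cH$. Since $(u_n,Hu_n)=E_{\lambda_n}+e_n\to E$, every limit point is a ground state of $H$.

Taking for $u_n$ the ground states of $K_{\lambda_n}$ proves that $H$ has a ground state. If (ii) failed along a sequence $\lambda_n\to0$, we could choose two such sequences, orthogonal to each other for every $n$. Then $H$ would have two orthogonal ground states, which is impossible.
\end{proof}

\section{Spectral measure estimates}\label{secMeas}

In this section $\chi<\infty$, and we prove (\ref{low}). To apply Theorem \ref{uniform}, we must control the weights $\scal{A_\lambda}^m$ on the vector $\sigma\psi$ with the right power of $\lambda$.

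\begin{prop}\label{weights}
For $f\in C_0^\infty(0,\frac12)$ and $m\ge0$,
\[
\|\scal{A_\lambda}^mf(K/\lambda)\sigma\psi\|\le C\lambda^{\frac{1+s}2}\qquad\text{for small }\lambda .
\]
\end{prop}

\begin{lemm}\label{regular}
For every integer $j\ge1$, $\psi\in D(A^j)$ and $\sup_{0<\lambda\le1}\|A_\lambda^j\psi\|<\infty$.
\end{lemm}

\begin{proof}
By (\ref{pull}), $a(k)\psi=-v(k)(K+k)^{-1}\sigma\psi$ for $k\in\R_+$. Moreover $\|(K+k)^{-1/2}\sigma\psi\|^2\le\chi/2$. Therefore
\begin{equation}\label{psi1}
\|(k\partial_k)^ja(k)\psi\|\le C_{jp}\,k^{\frac{s-1}2}\scal k^{-p}\qquad\text{for all }j,p\ge0 .
\end{equation}
For $k\in\R_+^m$, let $n_m(k)=\|(K+|k|)^{1/2}a(k)\psi\|$. Then $n_1\le Cv$. For $m\ge2$, (\ref{pull}) and (\ref{sandwich}) give
\[
n_m(k)\le C\sum_iv(k_i)\,|\hat k_i|^{-1/2}\,n_{m-1}(\hat k_i).
\]
By induction, $n_m(k)\le C_m|k|^{1/2}\prod_iv(k_i)k_i^{-1/2}$. Hence $\|a(k)\psi\|\le C_m\prod_iv(k_i)k_i^{-1/2}$, which is square integrable on $\R_+^m$. So all moments of $N$ are finite in the state $\psi$.

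For real numbers $x_1,\dots,x_n$ we have
\[
\Big(\sum_ix_i\Big)^{2j}\le n^{2j-1}\sum_ix_i^{2j}\le n^{4j-1}+\sum_ix_i^{4j}.
\]
Applying this in each $n$-boson sector gives
\[
\|A_\lambda^j\psi\|^2\le(\psi,N^{4j-1}\psi)+\|b_\lambda^{2j}a(\cdot)\psi\|^2_{L^2(\R_+;\cH)} .
\]
The operator $b_\lambda^{2j}$ is a polynomial in $k\partial_k$ with uniformly bounded coefficients, so the last term is bounded by (\ref{psi1}). The same argument applies to $A$ and $b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}]
Fix $f_0\in C_0^\infty(-\frac12,\frac12)$ with $f_0(0)=1$, so that $f_0(P)\psi=\psi$. The range of $\one_{[0,1/2)}(P_0)$ lies in $\psi_\lambda\otimes\cF^<$, and $(\psi_\lambda,\sigma\psi_\lambda)=0$. Hence $f(P_0)\sigma f_0(P_0)=0$. By Proposition \ref{upper}, as operators on $\cH$,
\begin{equation}\label{firstorder}
f(P)\sigma f_0(P)=f^\sharp\sigma f_0(P_0)+f(P_0)\sigma f_0^\sharp+\cO(\varepsilon^2\lambda^{1/2})=\cO(\varepsilon\lambda^{1/2}).
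\end{equation}
This operator therefore has norm $O(\varepsilon\lambda^{1/2})$ on $D(A_\lambda^m)$. We apply it to $\psi$ and use Lemma \ref{regular}.
\end{proof}

The same expansion identifies the leading term.

\begin{prop}\label{leading}
For real $f\in C_0^\infty(\frac18,\frac14)$, as $\lambda\to0$,
\[
\|f(K/\lambda)\sigma\psi\|^2=\chi^2\int f(k/\lambda)^2J(k)\,dk+o(\lambda^{1+s}).
\]
\end{prop}

\begin{proof}
Since $\psi=f_0(P_0)\psi+O(\varepsilon)$, the distance from $\psi$ to $\psi_\lambda\otimes\cF^<$ is $O(\varepsilon)$. The squared distance from $\psi$ to $\cH_\lambda$ is at most $\int_0^\lambda\|a(k)\psi\|^2dk=O(\varepsilon^2)$. The projections onto these two subspaces commute, and their product projects onto $\psi_\lambda\in\cH$. With a suitable phase for $\psi_\lambda$, we get $\psi=\psi_\lambda+O(\varepsilon)$. Then (\ref{firstorder}) gives
\begin{equation}\label{twoterms}
f(P)\sigma\psi=f^\sharp\sigma\psi_\lambda+f(P_0)\sigma f_0^\sharp\psi_\lambda+O(\varepsilon^2\lambda^{1/2}).
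\end{equation}

Both explicit terms contain exactly one soft boson. We regard them as $\cH_\lambda$-valued functions of its energy $k$, and we take $\tilde f$ and $\tilde f_0$ supported in $\{\operatorname{Re}z<\frac12\}$. The integrand defining $f^\sharp\sigma\psi_\lambda$ contains
\[
v(k)\Big(\frac{K_\lambda+k}\lambda-z\Big)^{-1}\sigma\,(K_\lambda-\lambda z)^{-1}\sigma\psi_\lambda .
\]
Recall that $\sigma\psi_\lambda\perp\psi_\lambda$. The component of the last expression orthogonal to $\psi_\lambda$ is thus holomorphic in $\{\operatorname{Re}z<\frac12\}$, and it does not contribute. The component along $\psi_\lambda$ has a single pole, at $z=k/\lambda$. The Cauchy--Pompeiu formula gives
\[
(f^\sharp\sigma\psi_\lambda)(k)=-f(k/\lambda)\,v(k)\,\big(\sigma\psi_\lambda,(K_\lambda-k)^{-1}\sigma\psi_\lambda\big)\,\psi_\lambda .
\]
For $f_0^\sharp\psi_\lambda$ the only pole is at $z=0$, and $(f_0^\sharp\psi_\lambda)(k)=-v(k)(K_\lambda+k)^{-1}\sigma\psi_\lambda$. The two terms in (\ref{twoterms}) therefore add up to
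\[
-f(k/\lambda)\,v(k)\,\chi_\lambda(k)\,\psi_\lambda,\qquad\chi_\lambda(k)=\int\Big(\frac1{p-k}+\frac1{p+k}\Big)d\mu_\lambda(p),
\]
where $\mu_\lambda$ is the spectral measure of $K_\lambda$ in $\sigma\psi_\lambda$.

It remains to show that $\chi_\lambda(k)\to\chi$ uniformly for $k\le\lambda/4$. We have $\psi_\lambda\to\psi$, and $\lambda P_0\to K$ in the norm resolvent sense by (\ref{Ntau}). So $\mu_\lambda$ converges weakly to the spectral measure $\mu$ of $K$ in $\sigma\psi$. On $\{p\ge r\}$, with $r>0$ fixed, the integrand converges uniformly to $2/p$. On $\operatorname{supp}\mu_\lambda\subset[\lambda/2,\infty)$ it is at most $3/p$. Finally, by (\ref{grif}) and (\ref{Glambda}),
\[
\int_{p<r}\frac{d\mu_\lambda(p)}p\le e\int\frac{e^{-p/r}}p\,d\mu_\lambda(p)\le e\int_{1/r}^\infty G(\tau)\,d\tau,
\]
which tends to $0$ with $r$, uniformly in $\lambda$. Hence $\chi_\lambda(k)\to2\int p^{-1}d\mu(p)=\chi$.
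\end{proof}

\begin{proof}[Proof of (\ref{low})]
Apply Theorem \ref{uniform} to $f(P)\sigma\psi$, with $f\in C_0^\infty(0,\frac12)$ equal to $1$ near $[\frac18,\frac14]$. It shows that $\mu$ has a smooth density $\rho$ on some interval $(0,\omega_0)$. For $x\in[\frac18,\frac14]$, the spectral density of $P$ in this vector is $\lambda\rho(\lambda x)$. By Proposition \ref{weights} and Assumption \ref{A1}, the functions
\[
r_\lambda(x)=\lambda^{-s}(\rho-\chi^2J)(\lambda x)
\]
are bounded in $C^j([\frac18,\frac14])$ for every $j$. By Proposition \ref{leading}, $\int f^2r_\lambda\to0$ for every real $f\in C_0^\infty(\frac18,\frac14)$. So $0$ is the only possible limit point of $r_\lambda$. By Ascoli's theorem, $r_\lambda\to0$ in every $C^j$, which is (\ref{low}).
\end{proof}

\section{Time decay estimates}\label{secTime}

We pass from the spectral measure to the evolution with an elementary estimate.

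\begin{prop}\label{fourier}
Let $g\in C^\infty(\R_+)$. Assume that, for every $j\ge0$, $g^{(j)}\in L^1(1,\infty)$ and $g^{(j)}(\omega)=o(\omega^{s-j})$ as $\omega\to0$. Then
\[
\int_0^\infty e^{-it\omega}g(\omega)\,d\omega=o(|t|^{-1-s}),\qquad|t|\to\infty .
\]
\end{prop}

\begin{proof}
Split $g$ with the cutoff $\vartheta(|t|\omega)$. The part near $0$ has $L^1$ norm $o(|t|^{-1-s})$. In the other part, integrate by parts $m>s+1$ times. Given $\eta>0$, the $m$-th derivative of $(1-\vartheta(|t|\omega))g(\omega)$ is bounded by $\eta\,\omega^{s-m}$ on an interval $(0,\omega_\eta)$ independent of $t$. It vanishes for $\omega<1/(2|t|)$. For large $|t|$, this part thus contributes at most $C\eta|t|^{-1-s}+C_\eta|t|^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thtime}]
By Theorem \ref{thmeasure}, the proposition applies to $g=\rho-\chi^2J$. This proves the first claim. If $J(k)\sim\alpha k^s$, then the functions $\lambda^{-s}J(\lambda x)$ converge to $\alpha x^s$ on $[1,2]$. They are bounded in every $C^j$, so their derivatives converge too. The proposition then applies to $J(k)-\alpha k^se^{-k}$, and the second claim follows from (\ref{standard}).
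\end{proof}

\section{Estimates away from the threshold}\label{secHigh}

We now use the full generator of dilations, so that $\delta T=[T,iA]$. The finiteness of $\chi$ is not needed until the last proof. We have
\[
e^{-i\theta A}He^{i\theta A}=\Delta(1-\sigma_x)+e^\theta H_f+\sigma\phi(e^{\theta b}v).
\]
This is a smooth function of $\theta$ with values in the bounded operators from $D(H)$ to $\cH$. For $j\ge1$, (\ref{Ntau}) gives
\begin{equation}\label{fullcomm}
\delta^jH=H_f+\sigma\phi(b^jv),\qquad\pm\delta^jH\le C_j(K+1),\qquad\delta H\ge\tfrac12K-C .
\end{equation}
The main point of this section is a strict Mourre estimate at every energy above $E$.

\begin{prop}\label{mourre}
Let $E'>E$ and $c<E'-E$. There is an open interval $I\ni E'$ such that
\[
\one_I(H)\,[H,iA]\,\one_I(H)\ge c\,\one_I(H).
\]
\end{prop}

We shall take a limit of states whose energy concentrates at $E'$. In this limit the commutator equals the energy carried by the bosons that escape. What remains cannot radiate, and we shall deduce that its energy is minimal.

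\subsection{The limit state}
Let $u_n$ be unit vectors in the range of $\one_{[E'-1/n,E'+1/n]}(H)$. They are bounded in $\cD$, and $(H-E')u_n\to0$ in $\cD$. We fix a free ultrafilter on $\mathbb N$ and write $\lim_n$ for limits along it.

Let $\cK^\infty$ be the space of bounded sequences $(w_n)$ in $\cD$, modulo those with $\lim_n\|w_n\|=0$. We give it the inner product $\lim_n(w_n,w_n')$ and call its completion $\cK$. By interpolation, a null sequence tends to $0$ in $\cD$ along the ultrafilter. Hence every continuous operator $T$ on $\cD$ acts on $\cK^\infty$, by $T[w_n]=[Tw_n]$.

In this way $\sigma$ defines a unitary involution of $\cK$. The action of $H-E'$ is symmetric and bounded below. It is essentially self-adjoint, because $(H-E'\pm i)^{-1}$ are continuous on $\cD$. Let $L$ be its closure. By the Stone--Weierstrass theorem, $F(L)$ is induced by $F(H-E')$ for $F\in C_0^\infty(\R)$. We set
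\[
u=[u_n],\qquad\cK_+=\operatorname{Ran}\one_{[0,\infty)}(L),
\]
so that $\|u\|=1$ and $Lu=0$. The space $\cK$ is a closed subspace of the usual ultrapower of $\cH$. Each of its elements is therefore represented by a bounded sequence in $\cH$, and $F(L)\cK\subset\cK^\infty$ for $F\in C_0^\infty(\R)$.

By (\ref{kernel}), the maps $f\mapsto\int f(k)a(k)u_n\,dk$ have bounded Hilbert--Schmidt norms from $L^2(\R_+^m,dk/(k_1\cdots k_m))$ to each $D(H^j)$. This bound passes to the limit, since it can be tested on finite orthonormal families. Hence there are kernels
\[
U_m\in L^2\big(\R_+^m,k_1\cdots k_m\,dk;D(L)\big),\qquad\Big[\int f(k)a(k)u_n\,dk\Big]=\int f(k)U_m(k)\,dk .
\]
Put $U_0=u$. Testing (\ref{pull}) against $f\in C_0^\infty(\R_+^m)$, we find that for almost every $k$,
\begin{equation}\label{hier}
(L+|k|)U_m(k)=-\sum_{i=1}^mv(k_i)\,\sigma U_{m-1}(\hat k_i).
\end{equation}

\begin{lemm}\label{noemission}
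For all $m\ge1$ and $\tau\in[0,\infty)^{m-1}$, the vector
\[
w_m(\tau)=\sigma e^{-\tau_{m-1}L}\sigma\cdots\sigma e^{-\tau_1L}\sigma u
\]
belongs to $\cK_+$. Here $w_1=\sigma u$.
\end{lemm}

\begin{proof}
We work in a separable closed subspace which reduces $L$ and $\sigma$ and contains the essential ranges of all the $U_m$. There $L$ has at most countably many eigenvalues, so $L+|k|$ is injective for almost every $k$.

Assume the claim for all indices less than $m$. Then $\|w_j(\tau)\|\le1$ for $j\le m$. For such $j$ we define
\begin{equation}\label{defF}
F_j(k)=\sum_{\pi\in\mathfrak S_j}\int_{\R_+^{j-1}}\exp\Big(-\sum_{l=1}^{j-1}\tau_l\,(k_{\pi(1)}+\dots+k_{\pi(l)})\Big)w_j(\tau)\,d\tau ,
\end{equation}
and we claim that
\begin{equation}\label{solved}
(L+|k|)U_j(k)=(-1)^jv(k_1)\cdots v(k_j)F_j(k),\qquad1\le j\le m .
\end{equation}
For $j=1$ this is (\ref{hier}). Suppose that it holds for some $j<m$. Then $F_j(k)\in\cK_+$, and injectivity gives
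\[
U_j(k)=(-1)^jv(k_1)\cdots v(k_j)\int_0^\infty e^{-\tau_j(L+|k|)}F_j(k)\,d\tau_j .
\]
Inserting this in (\ref{hier}) gives (\ref{solved}) for $j+1$.

Now let $g\perp\cK_+$. Identify the cyclic subspace of $g$ with $L^2(\R_+,d\nu(r))$, in such a way that $L$ is multiplication by $-r$. Let $w(\tau,r)$ be a jointly measurable version of the projection of $w_m(\tau)$ onto this subspace. Since $\int|w(\tau,r)|^2d\nu(r)\le1$, for $\nu$-almost every $r$ we have
\[
\int e^{-\eta|\tau|}\,|w(\tau,r)|\,d\tau<\infty\qquad\text{for all }\eta>0 .
\]
Define $F(k,r)$ by (\ref{defF}), with $j=m$ and $w(\tau,r)$ in place of $w_m(\tau)$. For these $r$, it is holomorphic in $k$ on $\{\operatorname{Re}k_i>0\text{ for all }i\}$.

We next use that $U_m$ is locally square integrable and that $v>0$. By (\ref{solved}) and Fubini's theorem, for $\nu$-almost every $r$ the function $F(k,r)/(|k|-r)$ belongs to $L^2_{\rm loc}(\R_+^m)$. Its numerator is continuous, and so
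\[
F(k,r)=0\qquad\text{for all }k\in\R_+^m\text{ with }|k|=r .
\]
If $m=1$, this says that $w(r)=0$. If $m\ge2$, analytic continuation gives
\begin{equation}\label{zeroF}
F\Big(\frac rm+iy_1,\dots,\frac rm+iy_m,\,r\Big)=0\qquad\text{for }y\in\R^m,\ \sum_iy_i=0 .
\end{equation}

Up to a null set, the space $\R^m/\R(1,\dots,1)$ is the disjoint union of the chambers $t_{\pi(1)}>\dots>t_{\pi(m)}$, for $\pi\in\mathfrak S_m$. On each chamber, the numbers $\tau_l(t)=t_{\pi(l)}-t_{\pi(l+1)}$ are coordinates ranging over $\R_+^{m-1}$, and the Jacobian does not depend on $\pi$. When $\sum_iy_i=0$, we have
\[
\sum_{l=1}^{m-1}\tau_l(t)\,(y_{\pi(1)}+\dots+y_{\pi(l)})=y\cdot t .
\]
So (\ref{zeroF}) says that the integrable function
\[
t\longmapsto\exp\Big(-\frac rm\sum_{l=1}^{m-1}l\,\tau_l(t)\Big)\,w(\tau(t),r)
\]
has zero Fourier transform. It follows that $w(\tau,r)=0$ almost everywhere. Hence $(g,w_m(\tau))=0$ for almost every $\tau$, and by continuity for every $\tau$.
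\end{proof}

\subsection{Positivity under local operations}
Let $\cM$ be the closed span of $u$ and of the vectors $e^{-\tau_mL}w_m(\tau)$, with $\tau_m\ge0$. It is invariant under $\sigma$ and under the semigroup $e^{-\tau L}$, so it reduces $L$. By Lemma \ref{noemission}, $\cM\subset\cK_+$.

Let $\cB$ be the algebra of continuous operators on $\cD$ which preserve $\cM\cap\cK^\infty$. Then
\begin{equation}\label{passive}
\lim_n\,(Tu_n,(H-E')Tu_n)\ge0\qquad\text{for all }T\in\cB .
\end{equation}
Since $\cM$ is closed, $\cB$ has the following closure property: if $T$ is continuous on $\cD$ and is a limit of elements of $\cB$ in the norm of operators from $D(H)$ to $\cH$, then $T\in\cB$.

\begin{lemm}\label{algebra}
The algebra $\cB$ contains all spin matrices, the operators $a(f)$ and $a^*(f)$ for $f\in L^2$ with compact support in $\R_+$, and the projections $\Gamma(1-\Pi_l)$.
\end{lemm}

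\begin{proof}
By construction, $\cB$ contains $\sigma$, $H$ and the resolvent of $H$. The identities
\[
\sigma H\sigma-H=2\Delta\sigma_x,\qquad H-\sigma_xH\sigma_x=2\sigma\phi(v)
\]
show that it contains all spin matrices, $\phi(v)$ and $V=H-H_f$. For large $p$, the series
\[
(H_f+p)^{-1}=(H+p)^{-1}\sum_{j\ge0}\big(V(H+p)^{-1}\big)^j
\]
converges in norm, so $(H_f+p)^{-1}\in\cB$. By the Stone--Weierstrass theorem and the closure property, $F(H_f)\in\cB$ for all bounded continuous $F$. In particular, $\cB$ contains
\[
e^{itH_f}\phi(v)e^{-itH_f}=a^*(e^{itk}v)+a(e^{itk}v).
\]
We integrate this in $t$ against Schwartz functions whose Fourier transforms are compactly supported in an open half-line. Since $v$ is smooth and positive, we obtain $a^*(f)$ and $a(f)$ for every $f\in C_0^\infty(\R_+)$. The closure property and (\ref{Ntau}) extend this to compactly supported $f\in L^2$.

It follows that $N_l=\dG(\Pi_l)\in\cB$. Let $\tilde k$ be equal to the left endpoint on each interval of the partition defining $\Pi_l$, and to $k$ elsewhere. Then $\tilde k\le k\le2\tilde k$, and $\Gamma(1-\Pi_l)=\one_{N_l=0}$ commutes with $\dG(\tilde k)$. This projection is therefore continuous on $\cD$. If $F$ has compact support, the number of bosons of energy at least $2^{-l}$ is bounded by some integer $p$ on the range of $F(H_f)$. Hence
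\[
\one_{N_l=0}\,F(H_f)=\prod_{j=1}^p(1-N_l/j)\,F(H_f)\in\cB .
\]
We conclude by letting $F$ tend to $1$.
\end{proof}

We define the escaping energy by
\[
e_\infty=\lim_n\,(u_n,H_fu_n)-\|k^{1/2}U_1\|^2 .
\]
To bound it from below, we replace the state of the spin and of finitely many modes by a trial state. The same device is used to characterize the ground states of quantum spin systems \cite{BKR}.

\begin{lemm}\label{escape}
We have $e_\infty\ge E'-E$.
\end{lemm}

\begin{proof}
Fix $l$ and write $\Pi^\perp=1-\Pi_l$. We factorize
\[
\cH=\mathcal E_l\otimes\cF(\operatorname{Ran}\Pi^\perp),\qquad\mathcal E_l=\C^2\otimes\cF(\operatorname{Ran}\Pi_l).
\]
Let $(e_j)$ be an occupation number basis of $\mathcal E_l$. Let $\eta\in\mathcal E_l$ be a unit vector with finitely many bosons which is an eigenvector of the parity. The operators $T_j=|\eta\rangle\langle e_j|\otimes1$ are finite sums of products of the operators listed in Lemma \ref{algebra}. So they belong to $\cB$.

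The terms of $H$ which couple the two factors are linear in $\sigma$, $a(f)$ or $a^*(f)$, with $f\in\operatorname{Ran}\Pi_l$. These operators are odd, so their expectations in $\eta$ vanish. Consequently
\[
\sum_j(T_ju_n,(H-E')T_ju_n)=(\eta,H\eta)+(u_n,\dG(\Pi^\perp k\Pi^\perp)u_n)-E' ,
\]
where $\eta$ is identified with its tensor product with the vacuum.

Only finitely many $e_j$ have at most $p$ bosons, and (\ref{passive}) applies to each of the corresponding terms. The sum of the other terms is at least
\[
(E-E')\,\|\one_{N_l>p}\,u_n\|^2\ge-C_l/p,
\]
because $N_l\le2^lH_f$. We take the limit in $n$ and then let $p\to\infty$. This gives
\[
E'\le(\eta,H\eta)+\lim_n\,(u_n,\dG(\Pi^\perp k\Pi^\perp)u_n).
\]
The operator $k-\Pi^\perp k\Pi^\perp$ has finite rank and a compactly supported kernel. The expectation of its second quantization is thus a finite sum of terms $(a(f)u_n,a(g)u_n)$, and its limit is $\|k^{1/2}U_1\|^2-\|k^{1/2}\Pi^\perp U_1\|^2$. Therefore
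\[
E'\le(\eta,H\eta)+e_\infty+\|k^{1/2}(1-\Pi_l)U_1\|^2 .
\]

The spaces $\mathcal E_l$ increase, so we can let $l\to\infty$ with $\eta$ fixed. The operators $k^{1/2}\Pi_lk^{-1/2}$ have norm at most $\sqrt2$ and converge strongly to $1$, so the last term tends to $0$. Finally, the finite particle vectors of $\bigcup_l\mathcal E_l$ are a form core for $H$, and this core is invariant under the parity. The infimum of $(\eta,H\eta)$ over the admissible $\eta$ is therefore $E$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Proposition \ref{mourre}]
If the proposition fails, we can choose the vectors $u_n$ above with $(u_n,\delta H\,u_n)<c$. Let $\mu'$ be the spectral measure of $L$ in $\sigma u$. By Lemma \ref{noemission} it is supported in $[0,\infty)$, and $U_1(k)=-v(k)(L+k)^{-1}\sigma u$. Since $2v\,bv=(kJ)'$, formula (\ref{fullcomm}) gives
\begin{align*}
\lim_n\,(u_n,\delta H\,u_n)&=e_\infty+\|k^{1/2}U_1\|^2+2\operatorname{Re}\int(bv)(k)\,(\sigma u,U_1(k))\,dk\\
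&=e_\infty+\iint\Big(\frac{kJ(k)}{(p+k)^2}-\frac{(kJ)'(k)}{p+k}\Big)dk\,d\mu'(p).
\end{align*}
The double integral converges absolutely because $s>0$. Its integrand is $-\partial_k\big(kJ(k)/(p+k)\big)$, and $kJ(k)/(p+k)$ vanishes as $k\to0$ and as $k\to\infty$. So the integral is zero, and $e_\infty\le c<E'-E$. This contradicts Lemma \ref{escape}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thres}]
By (\ref{fullcomm}) and Proposition \ref{mourre}, Theorem \ref{JMP} applies to $P=K$ and $B=A$ near every positive energy. We cover $I-E$ by finitely many of the resulting intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmeasure}]
The spectral measure of $K$ in $\sigma\psi$ has no atom at $0$, since $\chi<\infty$. By Lemma \ref{regular}, $\sigma\psi\in\bigcap_jD(A^j)$. The application of Theorem \ref{JMP} in the previous proof then shows that this measure has a smooth density $\rho$ on $\R_+$. We proved (\ref{low}) in Section \ref{secMeas}.

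For large $\lambda$, (\ref{fullcomm}) shows that $P=K/\lambda$ and $B=A$ satisfy the assumptions of Theorem \ref{JMP} on $(\frac12,2)$, with $c=\frac18$ and with $M_j$ independent of $\lambda$. The derivatives of $x\mapsto\lambda\rho(\lambda x)$ at $x=1$ are thus bounded as $\lambda\to\infty$. This is (\ref{high}).
\end{proof}

\end{document}
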